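\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{exa}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\opn}{\operatorname}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Perf}{\mathsf{Perf}}
\newcommand{\INJ}{\mathsf{Inj}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\V}{\mathrm{V}}
\newcommand{\RHom}{\mathrm{R}\opn{Hom}}
\newcommand{\supp}{\opn{supp}}
\newcommand{\thick}{\opn{thick}}
\newcommand{\Loc}{\opn{Loc}}
\newcommand{\Spec}{\opn{Spec}}
\newcommand{\Spc}{\opn{Spc}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
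\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Thick subcategories over commutative DG-rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a commutative DG-ring. We classify the thick subcategories of perfect DG-modules over $A$, with no hypothesis on finiteness, boundedness or characteristic. They are governed by the zero locus of the differential of $A$, taken modulo an explicit equivalence relation. When the graded ring underlying $A$ is noetherian, we also classify the localizing and colocalizing subcategories of $\D(A)$ and prove the telescope conjecture. The main step is an argument with Schur functors. It also proves Balmer's nerves of steel conjecture for every commutative ring spectrum.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

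Matlis \cite{Ma} showed that the indecomposable injective modules over a commutative noetherian ring are indexed by its prime ideals. By the work of Hopkins \cite{Ho} and Neeman \cite{Ne1}, the same primes classify the thick subcategories of perfect complexes and the localizing subcategories of the derived category. Thomason \cite{Th} extended the classification of thick subcategories to all commutative rings. This paper determines what takes the place of the prime spectrum for a commutative DG-ring $A$.

There are two obvious candidates. The first is $\Spec \HH^0(A)$. Shaul \cite{Sh} extended Matlis theory to noetherian non-positive DG-rings, and showed that this space indexes the indecomposable injective DG-modules. If $\HH(A)$ is bounded, it also classifies the localizing subcategories, by Shaul and Williamson \cite{SW}; see also \cite{AJL}. However, DG-rings given by generators and relations usually have unbounded cohomology. The second candidate is the homogeneous spectrum of $\HH(A)$. It classifies the thick subcategories when $\HH(A)$ is noetherian and $A$ is either formal \cite{BIK} or a $\mathbb{Q}$-algebra \cite{Mat1}. Both candidates are already too small for a non-positive DG-algebra on four generators (Example \ref{exa:four}).

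Our answer is visible on the level of cochains. Let $\V(A)$ be the space of homogeneous prime ideals of $A$ which contain the image of the differential. Each $\q\in\V(A)$ has a graded residue field $\kappa(\q)$, and $A\to\kappa(\q)$ is a map of DG-rings. Put
\[
\supp(M)=\{\q \mid M\otimes^{\mathrm L}_A\kappa(\q)\ne0\},\qquad
\q\sim\q' \iff \kappa(\q)\otimes^{\mathrm L}_A\kappa(\q')\neq 0 .
\]
Then $\sim$ is an equivalence relation. A union of equivalence classes will be called \emph{saturated}. Our first main result states:

\begin{thm}\label{thmI}
Let $A$ be a commutative DG-ring.
\begin{enumerate}
\item For perfect DG-modules $M,N$, one has $M\in\thick(N)$ if and only if $\supp(M)\subseteq\supp(N)$.
\item A subset of $\V(A)$ is the support of a perfect DG-module if and only if it is saturated, is closed, and has quasi-compact complement.
\item Taking supports is a bijection from the thick subcategories of $\Perf(A)$ to the unions of subsets as in (2).
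\item The map $\q\mapsto\{M\mid \q\notin\supp(M)\}$ is a bijection from $\V(A)/{\sim}$ to the Balmer spectrum $\Spc(\Perf(A))$.
\end{enumerate}
\end{thm}

\noindent The proof is completed in Section \ref{sec:thick}. For an ordinary ring $\sim$ is equality, and this is the affine case of Thomason's theorem.

Under a finiteness condition on cochains, the same space describes the whole derived category.

\begin{thm}\label{thmII}
Let $A$ be a commutative DG-ring whose underlying graded ring is noetherian.
\begin{enumerate}
\item The localizing subcategories of $\D(A)$ are in bijection with the subsets of $\V(A)/{\sim}$, and so are the colocalizing subcategories.
\item The telescope conjecture holds: every smashing subcategory of $\D(A)$ is generated by perfect DG-modules.
\item The space $\Spc(\Perf(A))$ is the topological quotient $\V(A)/{\sim}$.
\end{enumerate}
\end{thm}

\noindent Parts (1) and (2) are contained in Theorems \ref{thm:loc} and \ref{thm:tel}, and (3) is proved in Section \ref{sec:thick}. The theorem covers every DG-ring that is finitely generated over a noetherian ring. In particular, it covers the affine derived schemes of finite presentation over a field of characteristic zero. It does not extend to all DG-rings which are noetherian in the sense of \cite{Sh}; see Example \ref{exa:ext}.

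The difficulty in both theorems is to construct perfect DG-modules with small support. The usual tool is the Koszul complex, but it needs cycles, and the functions on $\V(A)$ need not come from cycles. We use Schur functors instead, and this argument is not specific to DG-rings.

Balmer \cite{Ba2} attached to each rigid tensor triangulated category a homological spectrum, which surjects onto its Balmer spectrum. The assertion that this map is bijective is known as the \emph{nerves of steel conjecture}. It was studied for ring spectra by Hyslop \cite{Hy}, and Barthel, Hyslop and Ramzi \cite{BHR} have shown that it fails for general tensor triangulated categories. We prove:

\begin{thm}\label{thmIII}
Let $\mathcal{C}$ be a small stably symmetric monoidal $\infty$-category which is generated, as a thick subcategory, by invertible objects. Then the nerves of steel conjecture holds for $\mathcal{C}$. In particular, it holds for the perfect modules over every $E_\infty$-ring spectrum, and for compact cellular motivic spectra.
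\end{thm}

\noindent This is proved at the end of Section \ref{sec:schur}. We know of no earlier proof for all $E_\infty$-rings, nor of an earlier classification of thick subcategories for all commutative DG-rings.

Several ingredients are adapted from earlier work. The nilpotence argument in Section \ref{sec:points} and its use in Corollary \ref{cor:hopkins} follow \cite{Ho,Ne1,Th}. Schur-finiteness is due to Deligne \cite{De}, and its behaviour in triangles was studied by Mazza \cite{Maz}. Producing finite complexes from idempotents of symmetric groups is an idea of J.~Smith; see \cite[Appendix C]{Ra}. The descent of classifications in Section \ref{sec:loc} is in the spirit of \cite{SW,BHSZ}, and the passage to the telescope conjecture is in the spirit of \cite{Ne1,BHS}.

\section{Preliminaries}

Our reference for DG-rings is \cite{Ye}. All DG-rings in this paper are $\mathbb{Z}$-graded, with differential $d$ of degree $+1$, and commutative: $ab=(-1)^{|a||b|}ba$, and $a^2=0$ if $|a|$ is odd. They are not assumed to be non-positive. A graded ring concentrated in even degrees is regarded as a DG-ring with $d=0$. Its space $\Spec^h$ of homogeneous primes is spectral, so it is compact in the constructible topology.

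A \emph{graded field} is a non-zero graded ring $K$, concentrated in even degrees, whose non-zero homogeneous elements are invertible. Every object of $\D(K)$ is a direct sum of shifts of $K$, and cohomology is a symmetric monoidal equivalence from $\D(K)$ to graded $K$-modules.

Fix a DG-ring $A$. In $\D(A)$ we write $\otimes$ for $\otimes^{\mathrm L}_A$, and $M^\vee$ for $\RHom_A(M,A)$. A semi-free DG-module is the directed union of its finite semi-free submodules. The category $\Perf(A)=\thick(A)$ consists of the direct summands in $\D(A)$ of finite semi-free DG-modules. Its objects are compact and dualizable, and its thick subcategories are tensor ideals.

A triangulated subcategory of $\D(A)$ is \emph{localizing} if it is closed under direct sums, and \emph{colocalizing} if it is closed under products. A localizing subcategory is closed under direct summands, under direct limits of DG-modules, and under all functors $M\otimes-$. A colocalizing subcategory is closed under direct summands and under all functors $\RHom_A(M,-)$. We write $\Loc(-)$ for the localizing subcategory generated by a class of objects.

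Let $\cL$ be a localizing subcategory generated by a set, and let $\cL^\perp$ consist of the objects receiving no non-zero map from $\cL$. Every $M$ lies in a functorial distinguished triangle
\begin{equation}\label{eqn:bous}
\Gamma M\to M\to LM\to \Gamma M[1],\qquad \Gamma M\in\cL,\quad LM\in\cL^\perp .
\end{equation}
One calls $\cL$ \emph{smashing} if $\cL^\perp$ is closed under direct sums.

If $\cL$ is generated by perfect DG-modules, then it is smashing, and $L$ induces a fully faithful functor on $\Perf(A)/(\cL\cap\Perf(A))$ by \cite[Theorem 2.1]{Ne2}. If $N$ is the image of an idempotent $e$, the cone of $1-e$ is $N\oplus N[1]$. Hence, in this situation:
\begin{equation}\label{eqn:neeman}
\begin{gathered}
\text{if $M$ is perfect and $N$ is a direct summand of $LM$,}\\
\text{then $N\oplus N[1]\cong LM'$ for some perfect $M'$.}
\end{gathered}
\end{equation}

A tensor triangulated category $\cT$ is \emph{rigid} if all its objects are dualizable. A \emph{prime} of $\cT$ is a proper thick tensor ideal which contains $X$ or $Y$ whenever it contains $X\otimes Y$. The primes form the Balmer spectrum $\Spc(\cT)$ of \cite{Ba1}. The sets $\{\mathfrak{P}\mid X\notin\mathfrak{P}\}$ are a basis for its closed subsets.

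\section{Points and tensor nilpotence}\label{sec:points}

\begin{dfn}
A \emph{point} of $A$ is a homogeneous prime ideal $\q$ of the graded ring $A$ such that $d(A)\subseteq\q$. We denote by $\kappa(\q)$ the graded field of fractions of $A/\q$, and by $\V(A)$ the set of points.
\end{dfn}

Odd elements square to zero, so they lie in every point. Thus $\V(A)=\Spec^h(\bar A)$, where $\bar A$ is the quotient of $A$ by the ideal generated by the odd elements and their differentials. We give $\V(A)$ the Zariski topology. Supports and the relation $\sim$ are defined as in the introduction. The K\"unneth formula over $\kappa(\q)$ gives
\[
\supp(M\otimes N)=\supp(M)\cap\supp(N).
\]

\begin{lem}\label{lem:equiv}
If $\q\sim\q'$, then $\kappa(\q)$ is a direct summand in $\D(A)$ of a direct sum of shifts of $\kappa(\q')$. The relation $\sim$ is an equivalence relation, and all supports are saturated.
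\end{lem}
\begin{proof}
The non-zero object $\kappa(\q)\otimes\kappa(\q')$ is a direct sum of shifts of $\kappa(\q)$, and also of $\kappa(\q')$. This gives the first claim, and shows that $\q$ and $\q'$ lie in the same supports. Applying this to the support of $\kappa(\q'')$ gives transitivity. Reflexivity follows from the multiplication map of $\kappa(\q)$, and symmetry is clear.
\end{proof}

\begin{lem}\label{lem:closed}
The support of a perfect DG-module is closed and has quasi-compact complement.
\end{lem}
\begin{proof}
Let $M$ be the image of an idempotent $e$ of a finite semi-free DG-module. Then $M\oplus M[1]$ is the cone of $1-e$, so we may assume that $M$ is semi-free of finite rank $n$. The differential of $M\otimes\bar A$ is a square-zero $n\times n$ matrix over $\bar A$. Its rank over $\kappa(\q)$ is at most $n/2$, with equality exactly when $\q\notin\supp(M)$. So the support is all of $\V(A)$ if $n$ is odd, and is cut out by the minors of size $n/2$ if $n$ is even.
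\end{proof}

\begin{dfn}
A DG-ideal $I\subseteq A$ is \emph{negligible} if there are DG-modules $N_1,\dots,N_t$ over $A/I$ such that $A\in\thick(N_1,\dots,N_t)$ in $\D(A)$.
\end{dfn}

This is a form of descendability in the sense of \cite{Mat2}. It implies that for every $M\in\D(A)$,
\begin{equation}\label{eqn:built}
M\in\thick(M\otimes N_i\mid i\le t),\qquad M\in\thick(\RHom_A(N_i,M)\mid i\le t).
\end{equation}
The generators on the right come from $\D(A/I)$. Consequently, if $I$ is negligible in $A$ and $J/I$ is negligible in $A/I$, then $J$ is negligible in $A$.

\begin{lem}\label{lem:odd}
If $y_1,\dots,y_n\in A$ have odd degree, then the DG-ideal generated by the $y_i$ and the $dy_i$ is negligible.
\end{lem}
\begin{proof}
By transitivity we may assume that there is one element $y$. Put $f=dy$. Multiplication by $f$ is null-homotopic, so $A$ is a direct summand of its cone. This cone is an extension of $A/fA$ by a shift of the annihilator of $f$, and both are DG-modules over $A/fA$. Hence $fA$ is negligible. In $A/fA$ the element $y$ is a cycle, and it generates a DG-ideal of square zero. Such an ideal is clearly negligible.
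\end{proof}

\begin{thm}\label{thm:nil}
Let $\eta:A\to N$ be a morphism in $\D(A)$ such that $\eta\otimes\kappa(\q)=0$ for all $\q\in\V(A)$. Then $\eta^{\otimes m}=0$ for some $m$.
\end{thm}
\begin{proof}
Say that $\eta$ is nilpotent on $M$ if $\eta^{\otimes m}\otimes M=0$ for some $m$. These $M$ form a thick subcategory, since the exponents add in a distinguished triangle. If $A\to R$ is a map of DG-rings, then $\eta$ is nilpotent on $R$ exactly when $\eta^{\otimes m}\otimes 1$ vanishes in $\HH^0(N^{\otimes m}\otimes R)$ for some $m$. In that case it is nilpotent on every DG-module over $R$.

Suppose that $\eta$ is not nilpotent on $A$. Cohomology commutes with direct limits, so by Zorn's lemma there is a DG-ideal $I$ which is maximal such that $\eta$ is not nilpotent on $A/I$. Replace $A$ by $A/I$ and $\eta$ by its base change. Now $\eta$ is nilpotent on every DG-module with non-zero annihilator, but not on $A$.

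By Lemma \ref{lem:odd}, $A$ has no non-zero odd elements, so $d=0$. If $a,b$ are non-zero and homogeneous with $ab=0$, then $aA$ and $A/aA$ both have non-zero annihilators, which is impossible. Thus $0\in\V(A)$.

Since $\eta\otimes\kappa(0)=0$, the class $\eta\in\HH^0(N)$ is killed by some homogeneous $a\ne0$. So $\eta$ factors through the cone $A/aA$ of $a$. Choosing $m$ with $\eta^{\otimes m}\otimes A/aA=0$, we get $\eta^{\otimes(m+1)}=0$, a contradiction.
\end{proof}

\begin{cor}\label{cor:ring}
A non-zero ring object of $\D(A)$ has non-empty support. If $A\to R$ is a map of DG-rings, then every point of $\supp(R)$ is equivalent to a point in the image of $\V(R)\to\V(A)$.
\end{cor}
\begin{proof}
If a ring object has empty support, then its unit $\eta$ is tensor nilpotent. Since $\eta$ factors through $\eta^{\otimes m}$, it is zero, and so is the ring object.

If $\p\in\supp(R)$, then $R\otimes\kappa(\p)$ is a non-zero ring object of $\D(R)$. So $\kappa(\mathfrak r)\otimes^{\mathrm L}_A\kappa(\p)\ne0$ for some $\mathfrak r\in\V(R)$. If $\q$ is the image of $\mathfrak r$, then $\kappa(\mathfrak r)$ is a direct sum of shifts of $\kappa(\q)$. Hence $\q\sim\p$.
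\end{proof}

\begin{cor}\label{cor:hopkins}
For perfect $M,N$, one has $M\in\thick(N)$ if and only if $\supp(M)\subseteq\supp(N)$.
\end{cor}
\begin{proof}
The condition is clearly necessary. Conversely, let $\xi:F\to A$ be the fiber of the coevaluation $A\to N\otimes N^\vee$. Then $\xi\otimes\kappa(\q)=0$ for $\q\in\supp(N)$, so $\xi\otimes M$ vanishes at every point. Applying Theorem \ref{thm:nil} to its transpose $A\to F^\vee\otimes M^\vee\otimes M$ gives $\xi^{\otimes m}\otimes M^{\otimes m}=0$ for some $m$.

Thus $M^{\otimes m}$ is a direct summand of $\opn{cone}(\xi^{\otimes m})\otimes M^{\otimes m}$, which is in $\thick(N)$ by the octahedral axiom. Finally, $M$ is a direct summand of $M\otimes M^\vee\otimes M$, so $M\in\thick(M^{\otimes m})$.
\end{proof}

\section{Schur functors and the separation of points}\label{sec:schur}

In this section $\cT$ is an essentially small rigid tensor triangulated category with unit $\one$, and $\Sigma_n$ is the symmetric group.

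\begin{dfn}
A \emph{residue functor} is a symmetric monoidal homological functor $h:\cT\to\cA$ whose kernel is a prime of $\cT$. Here $\cA$ is an abelian symmetric monoidal category with right exact tensor product.
\end{dfn}

For example, each $\q\in\V(A)$ gives a residue functor $\HH(-\otimes\kappa(\q))$ from $\Perf(A)$ to graded $\kappa(\q)$-modules.

Let $h$ be a residue functor. Each $h(X)$ is dualizable, hence flat. Since $h(X[1])\cong h(X)\otimes h(\one[1])$, a morphism is inverted by $h$ if and only if its cone lies in $\ker h$. For distinct prime numbers $p,p'$, the cones of $p\cdot\mathrm{id}_\one$ and $p'\cdot\mathrm{id}_\one$ have zero tensor product. So at most one prime number $p$ fails to be invertible in $\cA$. Put $\Lambda=\mathbb{Z}_{(p)}$ if there is one, and $\Lambda=\mathbb{Q}$ otherwise. Then $\cA$ is $\Lambda$-linear, and $\Lambda$ depends only on $\ker h$.

Let $P$ be a finitely generated projective right $\Lambda\Sigma_n$-module, given by an idempotent $t\times t$ matrix $e$ over $\Lambda\Sigma_n$. If $\Sigma_n$ acts on $U\in\cA$, let $P\otimes_{\Sigma_n}U$ be the image of $e$ on $U^{\oplus t}$. This is an exact functor of $U$. For $Y\in\cA$, put
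\[
S_P(Y)=P\otimes_{\Sigma_n}Y^{\otimes n}.
\]
We call $Y$ \emph{Schur-finite} if $S_P(Y)=0$ for some $n\ge0$ and some $P\neq0$.

\begin{lem}\label{lem:transfer}
For $X\in\cT$, the vanishing of $S_P(h(X))$ depends only on $\ker h$.
\end{lem}
\begin{proof}
Choose an integer $s$, invertible in $\Lambda$, such that $s(1-e)$ has entries in $\mathbb{Z}\Sigma_n$. Then $s(1-e)$ is an endomorphism of $(X^{\otimes n})^{\oplus t}$ in $\cT$. We have $S_P(h(X))=0$ if and only if $h$ inverts this endomorphism, that is, if and only if its cone lies in $\ker h$.
\end{proof}

\begin{lem}\label{lem:restrict}
Let $0\to\one\to Y\to Y'\to0$ be an exact sequence of flat objects of $\cA$. Let $n\geq1$, and let $P'$ be the restriction of $P$ to $\Sigma_{n-1}$. If $S_P(Y)=0$, then $S_{P'}(Y')=0$.
\end{lem}
\begin{proof}
Consider the $\Sigma_n$-equivariant maps
\[
\bigoplus_{i=1}^n Y^{\otimes (i-1)}\otimes\one\otimes Y^{\otimes (n-i)}\longrightarrow Y^{\otimes n}\longrightarrow\bigoplus_{j=1}^n Y'^{\otimes (j-1)}\otimes Y\otimes Y'^{\otimes (n-j)} .
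\]
For $i\ne j$ the $(i,j)$ component of the composite vanishes, because $\one\to Y\to Y'$ is zero. Up to the order of the factors, the $(i,i)$ component is the epimorphism $Y^{\otimes (n-1)}\to Y'^{\otimes (n-1)}$ followed by the monomorphism $Y'^{\otimes (n-1)}\to Y'^{\otimes (n-1)}\otimes Y$. So the image of the composite is $U=\opn{Ind}_{\Sigma_{n-1}}^{\Sigma_n}Y'^{\otimes (n-1)}$. As $U$ is a subquotient of $Y^{\otimes n}$, we get $S_{P'}(Y')\cong P\otimes_{\Sigma_n}U=0$.
\end{proof}

Here is the main step of the paper.

\begin{prop}\label{prop:key}
Let $h_1,h_2$ be residue functors of $\cT$, and let $f:\one\to X$ be a morphism such that $h_1(f)=0$ and $h_2(f)$ is a monomorphism. If $h_1(X)$ is Schur-finite, then $\ker h_1\neq\ker h_2$.
\end{prop}
\begin{proof}
Suppose that the kernels agree, and let $C$ be the cone of $f$. The assumptions on $f$ give exact sequences
\[
0\to h_1(X)\to h_1(C),\qquad 0\to\one\to h_2(X)\to h_2(C)\to0 .
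\]
Let $n$ be minimal such that $S_P(h_1(X))=0$ for some non-zero $P$ over $\Lambda\Sigma_n$. Then $n\ge1$, since the unit object is non-zero. Let $P'$ be the restriction of $P$ to $\Sigma_{n-1}$, which is again non-zero, finitely generated and projective.

Lemma \ref{lem:transfer} gives $S_P(h_2(X))=0$. Lemma \ref{lem:restrict} then gives $S_{P'}(h_2(C))=0$, and Lemma \ref{lem:transfer} gives $S_{P'}(h_1(C))=0$. By flatness, $h_1(X)^{\otimes(n-1)}$ embeds equivariantly in $h_1(C)^{\otimes(n-1)}$. Hence $S_{P'}(h_1(X))=0$, contradicting the minimality of $n$.
\end{proof}

To apply this we need Schur-finite objects in every characteristic.

\begin{lem}\label{lem:inv}
A finite direct sum of invertible objects of $\cA$ is Schur-finite.
\end{lem}
\begin{proof}
Let $Y=L_1\oplus\dots\oplus L_r$ with each $L_i$ invertible. Then $Y^{\otimes n}$ is the direct sum of the tensor products $L_w$, where $w$ runs over the words of length $n$ in $r$ letters. The symmetry of $L_i\otimes L_i$ is a scalar $\epsilon_i\in\opn{End}(\one)$ with $\epsilon_i^2=1$. So two permutations which take $w$ to the same word induce maps on $L_w$ that differ by a product of the $\epsilon_i$. Hence the image of $\Lambda\Sigma_n$ in $\opn{End}(Y^{\otimes n})$ lies in a $\Lambda$-module with $2^rr^{2n}$ generators. As $\Lambda$ is a principal ideal domain, each submodule of the image also has at most $2^rr^{2n}$ generators.

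If $\Lambda=\mathbb{Q}$, put $p=2$. For $m\geq1$, consider the partition
\[
\lambda=\bigl(m(p-1),\dots,2(p-1),p-1\bigr)\quad\text{of}\quad n=(p-1)m(m+1)/2 .
\]
Its hook lengths have the form $ap+u$ with $0\le a<m$ and $0<u<p$. Let $\delta$ be the degree of the corresponding irreducible representation. By the hook length formula, $n!/\delta$ is a unit of $\Lambda$, and
\[
\delta\ge \frac{n!}{(mp)^n}\ge \Bigl(\frac{n}{3mp}\Bigr)^{n}.
\]
Since $n/m\to\infty$, we may choose $m$ with $\delta^2>2^rr^{2n}$.

The representation has a $\Lambda$-lattice, and $n!/\delta$ is a unit. So Fourier inversion gives a central idempotent $b\in\Lambda\Sigma_n$ with $b\Lambda\Sigma_n\cong \mathrm{M}_\delta(\Lambda)$. A non-zero quotient ring of $\mathrm{M}_\delta(\Lambda)$ needs $\delta^2$ generators as a $\Lambda$-module. Hence $b$ acts as zero on $Y^{\otimes n}$, and we can take $P=b\Lambda\Sigma_n$.
\end{proof}

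\begin{thm}\label{thm:sep}
Let $A$ be a commutative DG-ring, and let $\q_1,\q_2\in\V(A)$ be inequivalent. Then there is a perfect DG-module whose support contains exactly one of them.
\end{thm}
\begin{proof}
Let $F\to\kappa(\q_2)$ be a semi-free resolution, and let $z\in F^0$ be a cycle lifting $1$. Since $F\otimes\kappa(\q_1)$ is acyclic, there is a finite semi-free submodule $X\subseteq F$ containing $z$ such that $z\otimes1$ is a boundary in $X\otimes\kappa(\q_1)$. Let $f:A\to X$ be the map given by $z$, and let $h_i=\HH(-\otimes\kappa(\q_i))$.

Then $h_1(f)=0$. The map $h_2(f)$ is injective, because $X\otimes\kappa(\q_2)\to\kappa(\q_2)$ sends $z\otimes1$ to $1$. The object $h_1(X)$ is a finite direct sum of shifts of $\kappa(\q_1)$, so it is Schur-finite by Lemma \ref{lem:inv}. By Proposition \ref{prop:key}, $\ker h_1\ne\ker h_2$.
\end{proof}

We now turn to Theorem \ref{thmIII}, and recall the setting from \cite[Sections 2 and 3]{Ba2}. The category $\opn{mod}\cT$ of finitely presented additive functors $\cT^{\mathrm{op}}\to\mathsf{Ab}$ is abelian, with a right exact tensor product extending that of $\cT$. The objects of $\cT$ are flat in it, and each of its objects is the image of a morphism of $\cT$.

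A \emph{homological prime} is a maximal proper Serre tensor ideal $\cB$ of $\opn{mod}\cT$. The functor $h_\cB:\cT\to(\opn{mod}\cT)/\cB$ is then a residue functor, and every prime of $\cT$ has the form $\ker h_\cB$. The nerves of steel conjecture for $\cT$ says that $\cB\mapsto\ker h_\cB$ is injective.

\begin{thm}\label{thm:nos}
Let $\cB_1$ be a homological prime of $\cT$ such that $h_{\cB_1}(X)$ is Schur-finite for all $X\in\cT$. Then $\cB_1$ is the only homological prime over $\ker h_{\cB_1}$.
\end{thm}
\begin{proof}
Let $\cB_2\ne\cB_1$ be a homological prime, and put $h_i=h_{\cB_i}$. Let $\Phi$ be the class of morphisms $f:\one\to X$ in $\cT$ such that $h_2(f)$ is a monomorphism. By Proposition \ref{prop:key}, it suffices to find $f\in\Phi$ with $h_1(f)=0$.

By flatness, $\Phi$ is closed under tensor products. Let $\cB$ consist of the $M\in\opn{mod}\cT$ such that, for some $f\in\Phi$, the map $M\otimes f:M\to M\otimes X$ is zero modulo $\cB_1$. This is a tensor ideal which contains $\cB_1$ and is closed under quotients. It is closed under subobjects because $X$ is flat. It is closed under extensions: if $f'$ works for a subobject of $M$ and $f''$ works for the quotient, then $f''\otimes f'$ works for $M$.

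Let $M\in\cB_2$, and write $M$ as the image of a morphism $u:Y\to Z$ of $\cT$. Then $h_2(u)=0$, so $h_2$ also kills the transpose $g:Y\otimes Z^\vee\to\one$. Let $f:\one\to X$ be the map to the cone of $g$. Then $f\in\Phi$, and $fg=0$. Transposing back, $u\otimes f:Y\to Z\otimes X$ is zero. Since $M\otimes X$ embeds in $Z\otimes X$, we get $M\otimes f=0$.

Thus $\cB$ is a Serre tensor ideal containing $\cB_1$ and $\cB_2$. By maximality $\one\in\cB$, which gives the required $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmIII}]
Let $\cT$ be the homotopy category of $\mathcal{C}$. It is rigid, since it is generated by dualizable objects. Let $h$ be a residue functor. By Theorem \ref{thm:nos}, it suffices to show that every $h(X)$ is Schur-finite.

This property passes to direct summands, so we may assume that $X$ has a finite filtration in $\mathcal{C}$ with invertible subquotients. Let $Y$ be their direct sum. By Lemma \ref{lem:inv}, $S_P(h(Y))=0$ for some non-zero $P$ over some $\Lambda\Sigma_n$.

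The associated graded functor on filtered objects is symmetric monoidal \cite[Section 3.2]{Lu}. So $X^{\otimes n}$ has a finite $\Sigma_n$-equivariant filtration whose associated graded object is $Y^{\otimes n}$. Applying $h$ and then the exact functor $P\otimes_{\Sigma_n}-$ to the triangles of this filtration gives $S_P(h(X))=0$.

Finally, the perfect modules over an $E_\infty$-ring are generated by the unit, and the compact cellular motivic spectra are generated by the spheres, which are invertible.
\end{proof}

\section{Localizing subcategories and the telescope conjecture}\label{sec:loc}

\begin{dfn}
A \emph{noetherian reduction} of $A$ is a noetherian quotient $B=A/I$, where $I$ is a negligible DG-ideal containing all elements of odd degree.
\end{dfn}

\begin{exa}\label{exa:red}
If the graded ring underlying $A$ is noetherian, then finitely many odd elements generate the same ideal as all of them. So $\bar A$ is a noetherian reduction, by Lemma \ref{lem:odd}.

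If $A$ is non-positive, $\HH(A)$ is bounded and $\HH^0(A)$ is noetherian, then truncation shows that $\HH^0(A)$ is a noetherian reduction. In this case the results below recover the classification in \cite{SW}.
\end{exa}

Throughout this section $B$ is a noetherian reduction of $A$, and $T=\Spec^h(B)\subseteq\V(A)$. Supports and saturated sets are taken inside $T$. In the first case of Example \ref{exa:red} we have $T=\V(A)$.

\begin{lem}\label{lem:gen}
The objects $\kappa(\q)$, $\q\in T$, generate $\D(A)$ as a localizing subcategory.
\end{lem}
\begin{proof}
Let $\cL$ be the localizing subcategory of $\D(B)$ which they generate. If $B\notin\cL$, choose a homogeneous ideal $J$ which is maximal such that $B/J\notin\cL$. For homogeneous $a\notin J$, the module $B/J$ is an extension of $B/(J+aB)$ by a shift of $B/(J:a)$. Hence $(J:a)=J$, so $J$ is prime.

The quotient $\kappa(J)/(B/J)$ is a directed union of shifts of the modules $B/(J+aB)$, so it is in $\cL$. Then $B/J\in\cL$, a contradiction. Thus $\cL=\D(B)$, and the lemma follows because $I$ is negligible.
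\end{proof}

For saturated $Z\subseteq T$, let $\cL_Z$ be the localizing subcategory $\{M\mid\supp(M)\subseteq Z\}$.

\begin{thm}\label{thm:loc}
For every $M\in\D(A)$ one has
\[
\Loc(M)=\Loc(\kappa(\q)\mid\q\in\supp(M)).
\]
The map $Z\mapsto\cL_Z$ is a bijection from the saturated subsets of $T$ to the localizing subcategories of $\D(A)$. The colocalizing subcategories are also in bijection with the saturated subsets of $T$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:gen}, $M=M\otimes A$ is in the localizing subcategory generated by the objects $M\otimes\kappa(\q)$. Each of these lies in $\Loc(M)$ and is a direct sum of shifts of $\kappa(\q)$. This proves the first claim.

So a localizing subcategory is generated by the $\kappa(\q)$ which it contains. These $\q$ form a saturated set by Lemma \ref{lem:equiv}. For saturated $Z$, we have $\kappa(\q)\in\cL_Z$ exactly when $\q\in Z$. This gives the bijection.

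For colocalizing subcategories, use the objects $\RHom_A(\kappa(\q),M)$ in place of $M\otimes\kappa(\q)$. A direct sum of shifts of $\kappa(\q)$ is a direct summand of a product of such shifts. So the same argument shows that a colocalizing subcategory is generated by the $\kappa(\q)$ which it contains, and that these $\q$ form a saturated set. By adjunction,
\begin{equation}\label{eqn:homfields}
\RHom_A(\kappa(\q),\kappa(\p))\ne0\iff\q\sim\p .
\end{equation}
Hence a saturated set $Z$ arises from the colocalizing subcategory of those $M$ with $\RHom_A(\kappa(\q),M)=0$ for all $\q\notin Z$.
\end{proof}

\begin{prop}\label{prop:perp}
If $Z\subseteq T$ is saturated and closed under specialization, then $\cL_Z^\perp=\cL_{T\setminus Z}$.
\end{prop}
\begin{proof}
Step 1: Assume that $A=B$. Then $\sim$ is equality, since for distinct primes some element acts invertibly on one residue field and as zero on the other. The Koszul complex $K_\q$ on a finite set of homogeneous generators of $\q$ is perfect. Both $K_\q$ and $K_\q^\vee$ have support $\overline{\{\q\}}$.

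By Theorem \ref{thm:loc}, the $K_\q$ with $\q\in Z$ generate $\cL_Z$. So $N\in\cL_Z^\perp$ if and only if $K_\q^\vee\otimes N=0$ for all $\q\in Z$. This holds if and only if $\supp(N)\cap Z=\emptyset$.

Step 2: Let $A$ be arbitrary and let $N\in\D(B)$. Write $\supp_B$ for supports computed in $\D(B)$. Theorem \ref{thm:loc} for $B$ shows that $\supp(N)$ is the saturation of $\supp_B(N)$.

For $M\in\D(A)$ we have $\supp_B(B\otimes M)=\supp(M)$. So the objects $B\otimes M$ with $M\in\cL_Z$ generate the localizing subcategory of $\D(B)$ attached to $Z$. By adjunction and Step 1, $N\in\cL_Z^\perp$ if and only if $\supp_B(N)\cap Z=\emptyset$. As $Z$ is saturated, this is equivalent to $N\in\cL_{T\setminus Z}$.

Step 3: If $M\in\cL_{T\setminus Z}$, then the objects $M\otimes N_i$ of \eqref{eqn:built} lie in $\cL_{T\setminus Z}$ and come from $\D(B)$. By Step 2 they lie in $\cL_Z^\perp$, and hence so does $M$.

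Conversely, if $M\in\cL_Z^\perp$, then the objects $\RHom_A(N_i,M)$ lie in $\cL_Z^\perp$ and come from $\D(B)$. By Step 2 they lie in $\cL_{T\setminus Z}$, and hence so does $M$.
\end{proof}

For $Z$ as in the proposition, write $\Gamma_Z$ and $L_Z$ for the functors in \eqref{eqn:bous}. Tensoring that triangle with residue fields gives
\begin{equation}\label{eqn:supps}
\supp(\Gamma_ZM)=\supp(M)\cap Z,\qquad\supp(L_ZM)=\supp(M)\setminus Z .
\end{equation}

\begin{thm}\label{thm:tel}
The following are equivalent for a saturated subset $Z\subseteq T$:
\begin{enumerate}
\item $Z$ is closed under specialization.
\item $Z$ is a union of supports of perfect DG-modules.
\item $\cL_Z$ is generated by perfect DG-modules.
\item $\cL_Z$ is smashing.
\end{enumerate}
\end{thm}
\begin{proof}
The implication (2) $\implies$ (3) follows from Theorem \ref{thm:loc}, and (3) $\implies$ (4) is clear.

(4) $\implies$ (1): Suppose that $\q\subseteq\p$, with $\q\in Z$ and $\p\notin Z$. By \eqref{eqn:homfields}, $\kappa(\p)\in\cL_Z^\perp$. Let $E$ be the graded injective hull of $B/\p$ over $B$. By graded Matlis theory \cite[Section 3.6]{BH}, $E$ is the union of the submodules $(0:_E\p^n)$, whose successive quotients are graded $\kappa(\p)$-modules. Since $\cL_Z^\perp$ is localizing, it contains $E$.

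The map $B/\q\to B/\p\to E$ extends to a non-zero map $\kappa(\q)\to E$. This map is non-zero on cohomology, and hence non-zero in $\D(A)$. This contradicts $\kappa(\q)\in\cL_Z$.

(1) $\implies$ (2): Supports of perfect DG-modules are closed, and they are stable under finite intersections. As $T$ is noetherian, each $\q\in T$ lies in a smallest such support $c(\q)$. Suppose that $c(\q)\not\subseteq Z$ for some $\q\in Z$, and choose such a $\q$ with $c(\q)$ minimal. Let $[\q]$ be its equivalence class, and put
\[
W=c(\q)\setminus[\q],\qquad Y=W\cap Z .
\]
If $\p\in W$, then $c(\p)\subseteq c(\q)$, and Theorem \ref{thm:sep} shows that $\q\notin c(\p)$. Hence $c(\p)\subseteq W$. If moreover $\p\in Z$, then $c(\p)\subseteq Z$ by minimality. So $W$ and $Y$ both satisfy (2). In particular, they are saturated and closed under specialization, and $\cL_Y$ is generated by perfect DG-modules.

Let $M$ be perfect with support $c(\q)$, and consider the triangle
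\[
\Gamma_ZL_YM\to L_YM\to L_ZL_YM\to\Gamma_ZL_YM[1].
\]
By \eqref{eqn:supps}, $N=\Gamma_ZL_YM$ has support $[\q]$, while $L_ZL_YM$ has support $c(\q)\setminus Z\subseteq W$. Proposition \ref{prop:perp}, applied to $W$, shows that the last map vanishes. Thus $N$ is a direct summand of $L_YM$.

By \eqref{eqn:neeman}, there is a perfect $M'$ with $L_YM'\cong N\oplus N[1]$. Then $\supp(M')\setminus Y=[\q]$, so $\q\in\supp(M')\subseteq Z$. This contradicts $c(\q)\not\subseteq Z$.
\end{proof}

\section{The thick subcategory theorem}\label{sec:thick}

We return to an arbitrary commutative DG-ring $A$.

\begin{prop}\label{prop:realize}
Every saturated closed subset $Z\subseteq\V(A)$ with quasi-compact complement is the support of a perfect DG-module.
\end{prop}
\begin{proof}
Suppose first that the graded ring underlying $A$ is noetherian. By Theorem \ref{thm:tel}, each of the finitely many generic points of $Z$ lies in the support of a perfect DG-module which is supported in $Z$. Their direct sum has support $Z$.

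In general, $Z$ is the zero locus of even homogeneous elements $a_1,\dots,a_n\in A$. Put $R=\bar A/(a_1,\dots,a_n)$ and $R_j=\bar A[a_j^{-1}]$. Since $Z$ is saturated, Corollary \ref{cor:ring} gives $\supp(R)\subseteq Z$ and $\supp(R_j)\cap Z=\emptyset$. So the ring object $R\otimes R_j$ has empty support, and it is zero by the same corollary.

Write $A$ as the directed union of its finitely generated DG-subrings $A'$ containing the $a_j$. Their underlying graded rings are noetherian. Define $Z'\subseteq\V(A')$, $R'$ and $R_j'$ as above, using $A'$ in place of $A$. Derived tensor products commute with direct limits, so
\[
\varinjlim_{A'}\HH^0(R'\otimes^{\mathrm L}_{A'}R'_j)=\HH^0(R\otimes^{\mathrm L}_AR_j)=0 .
\]
Choose $A'$ such that $1\otimes 1$ vanishes in $\HH^0(R'\otimes^{\mathrm L}_{A'}R'_j)$ for every $j$.

If $\q\in Z'$ and $\p\in\V(A')\setminus Z'$, then $\kappa(\q)$ is an $R'$-algebra and $\kappa(\p)$ is an $R'_j$-algebra for some $j$. So the unit of $\kappa(\q)\otimes^{\mathrm L}_{A'}\kappa(\p)$ vanishes, and $\q\not\sim\p$. Thus $Z'$ is saturated. By the first paragraph, $Z'=\supp(M')$ for some $M'\in\Perf(A')$. The support of $A\otimes^{\mathrm L}_{A'}M'$ is the inverse image of $Z'$, which is $Z$.
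\end{proof}

\begin{proof}[Proof of Theorem \ref{thmI}]
Part (1) is Corollary \ref{cor:hopkins}. Part (2) follows from Lemmas \ref{lem:equiv} and \ref{lem:closed} and Proposition \ref{prop:realize}.

(3): Supports of perfect DG-modules are open and closed in the constructible topology, which is compact. So if $\supp(M)$ is covered by supports of objects of a thick subcategory, it is contained in the support of a finite direct sum of them. By (1), $M$ then lies in that subcategory. Thus a thick subcategory is determined by the union of its supports, and (2) identifies these unions.

(4): The map is well defined by Lemma \ref{lem:equiv} and the K\"unneth formula. It is injective by Theorem \ref{thm:sep}. Let $\mathfrak P$ be a prime of $\Perf(A)$. For $M\notin\mathfrak P$ and $N\in\mathfrak P$, the constructible set $\supp(M)\setminus\supp(N)$ is non-empty by (1). These sets are stable under finite intersections, as one sees from $M\otimes M'$ and $N\oplus N'$. By compactness they have a common point, and this point maps to $\mathfrak P$.
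\end{proof}

\begin{proof}[Proof of Theorem \ref{thmII}]
Parts (1) and (2) follow from Example \ref{exa:red} and Theorems \ref{thm:loc} and \ref{thm:tel}. Every open subset of $\V(A)$ is now quasi-compact. So by Theorem \ref{thmI}(2), the supports of perfect DG-modules are exactly the saturated closed subsets. Together with Theorem \ref{thmI}(4), this gives (3).
\end{proof}

\section{Comparison with cohomology and with injective DG-modules}

We finish by comparing $\V(A)/{\sim}$ with the two candidates from the introduction. In positive characteristic the second candidate is always correct.

\begin{cor}
Let $A$ be a commutative DG-algebra over $\mathbb{F}_p$. Then $\sim$ is equality, and
\[
\Spc(\Perf(A))\cong\V(A)\cong\Spec^h\HH(A).
\]
\end{cor}
\begin{proof}
Consider the ring map $\HH^{\mathrm{even}}(A)\to\bar A$. The $p$-th power of an even element is a cycle, so the image contains the $p$-th power of every homogeneous element.

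Let $z$ be a homogeneous even cycle which maps to zero. Write $z=w+\sum a_i\,dy_i$, where $w$ is a sum of products of two odd elements, the $a_i$ are even, and the $y_i$ are odd. Then
\[
z^p=\sum a_i^p(dy_i)^p=d\Bigl(\sum a_i^p\,y_i\,(dy_i)^{p-1}\Bigr).
\]
So the kernel is a nil ideal, and $\V(A)\to\Spec^h\HH(A)$ is a homeomorphism. Distinct points are therefore separated by the cone of a cycle, so they are inequivalent. Now apply Theorem \ref{thmI}.
\end{proof}

In characteristic zero $\sim$ can be non-trivial. If $A=\mathbb{Q}[y,x]$ with $|y|=-1$, $|x|=-2$ and $dx=y$, then $\V(A)$ has two points. They are equivalent, since $A$ is quasi-isomorphic to $\mathbb{Q}$. On the other hand, inequivalent points can be invisible in cohomology.

\begin{exa}\label{exa:four}
Let $A=\mathbb{Q}[y_1,y_2,y_3,x]$, with $|y_i|=-1$, $|x|=-4$, $dy_i=0$ and $dx=y_1y_2y_3$. Every cycle of negative degree lies in the nilpotent ideal $\q=(y_1,y_2,y_3)$. So $\Spec\HH^0(A)$ and $\Spec^h\HH(A)$ each have a single point. The points of $A$ are $\q$ and $\m=\q+(x)$.

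Let $M$ be semi-free on $e_0,e_1,e_2$, of degrees $0,-2,-5$, with
\[
de_0=0,\qquad de_1=y_1e_0,\qquad de_2=xe_0-y_2y_3e_1 .
\]
The map $A\to M$ given by $e_0$ is zero after tensoring with $\kappa(\q)$, and non-zero after tensoring with $\kappa(\m)$. By Lemma \ref{lem:equiv}, $\q\not\sim\m$. Hence $\Perf(A)$ has exactly three thick subcategories, and $\D(A)$ has exactly four localizing subcategories.
\end{exa}

Now let $A$ be non-positive and noetherian in the sense of \cite{Sh}: the ring $\HH^0(A)$ is noetherian, and each $\HH^i(A)$ is a finitely generated module over it. Each $\bar\p\in\Spec\HH^0(A)$ gives a point of $A$, namely the kernel of $A\to\kappa(\bar\p)$, and distinct primes give inequivalent points.

It is shown in \cite{Sh} that every object of the category $\INJ(A)$ of injective DG-modules is a direct sum of indecomposable objects $E(A,\bar\p)$. Their cohomology is
\[
\HH^n(E(A,\bar\p))\cong\opn{Hom}_{\HH^0(A)}(\HH^{-n}(A),\bar E(\bar\p)),
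\]
where $\bar E(\bar\p)$ is the injective hull of $\kappa(\bar\p)$ over $\HH^0(A)$. The next result identifies the part of $\D(A)$ which these objects generate.

\begin{cor}
Let $A$ be a non-positive DG-ring whose underlying graded ring is noetherian. Then $\Loc(E(A,\bar\p))=\Loc(\kappa(\bar\p))$ for every $\bar\p\in\Spec\HH^0(A)$. Hence $\INJ(A)$ generates $\D(A)$ if and only if every point of $A$ is equivalent to a point of $\Spec\HH^0(A)$.
\end{cor}
\begin{proof}
The cohomology modules of $E(A,\bar\p)$ are $\bar\p$-local and $\bar\p$-torsion, so they lie in $\Loc(\kappa(\bar\p))$. Since $E(A,\bar\p)$ is the direct limit of its truncations, which have bounded cohomology, it lies there too. It is non-zero, so Theorem \ref{thm:loc} gives both claims.
\end{proof}

For instance, the injective DG-modules do not generate $\D(A)$ in Example \ref{exa:four}. Our last example, of the kind studied in \cite{DP}, shows that the hypothesis of Theorem \ref{thmII} cannot be replaced by the noetherian condition of \cite{Sh}.

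\begin{exa}\label{exa:ext}
Let $A$ be the exterior algebra over a field $k$ on $y_1,y_2,\dots$, with $|y_i|=1-2i$ and $d=0$. It is noetherian in the sense of \cite{Sh}, and its only point is $\m=(y_1,y_2,\dots)$.

The injective DG-module $E=\opn{Hom}_k(A,k)$ is free over each subalgebra $k[y_1,\dots,y_n]$, and $E=\m E$. Therefore
\[
k\otimes^{\mathrm L}_AE\cong\varinjlim_n E/(y_1,\dots,y_n)E=0 .
\]
So $E$ is a non-zero object with empty support, and $\Loc(E)$ is neither $0$ nor $\D(A)$. Theorem \ref{thmI} still applies, and shows that $\Perf(A)$ has no non-zero proper thick subcategory.
\end{exa}

\end{document}
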